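\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Bounded basins of entire functions]
{A fixed point count without external rays and the boundaries of bounded
basins of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
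Let $U$ be a bounded attracting or parabolic periodic Fatou component of an
entire function $f$. For polynomials, $U$ is a Jordan domain by a theorem of
Roesch and Yin. For transcendental $f$ it was not known whether $U$ can be a
Lake of Wada. We prove that it cannot, with no assumption on the growth or the
singular values of $f$. The complement of $\ol U$ is connected, the impressions
of the prime ends of $U$ are pairwise disjoint, and every periodic point of
$\partial U$ is accessible from both sides. If $\partial U$ contains no
critical point of the return map, then it is a Jordan curve.

The main tool is the identity
\[
\sum_p \mult(p)=1+\sum_p a(p).
\]
Here $p$ runs over the fixed points in an invariant non-separating continuum
whose boundary lies in the Julia set, and $a(p)$ counts invariant accesses to
$p$ from outside.
\end{abstract}

\maketitle

\section{Introduction}

The boundary of a bounded Fatou component of a polynomial is usually studied
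from the outside. Pairs of periodic external rays cut the Julia set into
pieces, different non-repelling cycles fall into different pieces, and what
cannot be cut apart is charged to a critical point. A transcendental entire
function need not have rays, and its bounded Fatou components can be wild:
Mart\'i-Pete, Rempe and Waterman \cite{MRW} constructed bounded wandering
domains that are \emph{Lakes of Wada}, so that three or more domains have the
same boundary. To our knowledge it has been open whether a bounded attracting
or parabolic component can behave in this way. We show that it cannot, and
carry several parts of the polynomial picture over to all entire functions.

\begin{itemize}
\item The closure of such a component does not separate the plane, and its
boundary maps monotonically onto its circle of prime ends.
\item All periodic points of the boundary are accessible, from the inside and
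from the outside.
\item Distinct bounded periodic components, Siegel disks included, touch in at
most one point.
\item The boundary of a bounded attracting or parabolic component can fail to
be a Jordan curve only if it contains a critical point of the return map.
\item The cuts needed for all this are produced by counting fixed points. If an
invariant continuum had too few invariant accesses, it would have too few fixed
points.
\end{itemize}

Throughout, $f$ is an entire function which is neither constant nor affine, and
$J$ is its Julia set. A \emph{continuum} is a compact connected subset of $\C$
with more than one point. A compact set is \emph{full} if its complement is
connected. A point $p$ is \emph{accessible} from an open set if some curve in
that set converges to $p$. Attracting and parabolic components are periodic by
definition.

\begin{thm}\label{t:main}
Let $U$ be a bounded attracting or parabolic Fatou component of $f$, of period
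$N$. Then the following holds.
\begin{enumerate}
\item The set $\C\sm\ol U$ is connected. In particular, $U$ is not a Lake of
Wada.
\item The impressions of distinct prime ends of $U$ are disjoint. The
impression of every (pre)periodic prime end is a point.
\item Every periodic point of $\partial U$ is accessible from $U$.
\item If $\partial U$ contains no critical point of $f^N$, then $U$ is a Jordan
domain.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:wada}
If the closure of a bounded Fatou component of $f$ separates the plane, then
this component is either wandering or eventually mapped onto a Siegel disk.
\end{cor}

The first step is a separation theorem, valid for Siegel disks as well.

\begin{thm}\label{t:sep}
Let $U$ be a bounded periodic Fatou component of $f$.
\begin{enumerate}
\item Every periodic point of $\partial U$ is repelling or parabolic, and is
accessible from the unbounded component of $\C\sm\ol U$.
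\item If $V\ne U$ is a bounded periodic Fatou component, then $\ol U\cap\ol V$
is empty or is a single periodic point.
\end{enumerate}
\end{thm}

Both theorems rest on a count. Call a full continuum $K$ \emph{admissible} if
$f(K)\subset K$ and $\partial K\subset J$. For a fixed point $p\in K$ we use
the following notation.

\smallskip
\begin{tabular}{ll}
$\mult(p)$ & is the order of $p$ as a zero of $f(z)-z$;\\
$a(p)$ & is the number of \emph{channels} at $p$, that is, of invariant\\
& accesses to $p$ from outside $K$ (see Definition~\ref{d:chan}).
\end{tabular}

\begin{thm}[The Fixed Point Count]\label{t:count}
If $K$ is admissible, then all numbers $a(p)$ are finite and
\[
\sum_{p\in K,\ f(p)=p}\mult(p)=1+\sum_{p\in K,\ f(p)=p}a(p).
\]
\end{thm}

Some comments on these statements and on earlier work are in order.

\begin{enumerate}
\item For polynomials, Theorem~\ref{t:sep} follows from the landing theorem for
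periodic points and the separation theorem of Goldberg and Milnor \cite{GM}, in
the form given by Kiwi \cite{Ki}. Theorem~\ref{t:main} is then contained in the
theorem of Roesch and Yin \cite{RY}.

\item Our plan is taken from the work of Blokh, Childers, Levin, Oversteegen
and Schleicher \cite{BCLOS} on the extended Fatou--Shishikura inequality. They
cut a polynomial Julia set into \emph{fibers} by periodic rays, use a fixed
point theorem for subcontinua to show that certain periodic fibers are points,
and associate the remaining phenomena with critical points. We follow these
three steps in a setting where no rays are given.

\item Benini and Fagella \cite{BF1} proved a separation theorem for entire
functions with bounded singular set and finite order whose periodic rays land.
In \cite{BF2} separation of Fatou components appears as a hypothesis. Bounded
components are known to be Jordan domains for hyperbolic \cite{BFR} and for
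strongly geometrically finite \cite{ARS} functions. All these results restrict
the singular values. Ours do not, but they say nothing about unbounded
components.

\item Boc Thaler \cite{BT} asked whether the closure of a bounded simply
connected Fatou component of an entire function has connected complement. The
wandering domains of \cite{MRW} show that in general it does not.
Corollary~\ref{c:wada} gives a positive answer throughout all attracting and
parabolic basins. Its proof uses the recent theorem that wandering domains
cannot have bounded orbits \cite{DPU,PRW}.

\item Przytycki and Zdunik \cite{PZ} proved that accessible periodic points are
dense in the boundary of a basin. The classical arguments for the accessibility
of \emph{every} repelling periodic point (see \cite{EL,Mi}) use complete
invariance of the basin, which is not available in Theorem~\ref{t:main}(3).

\item The proof of Theorem~\ref{t:count} is a version of Bell's formula ``index
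equals variation plus one'', see \cite{BFMOT}. In the applications to dynamics
given there, fixed rays are known in advance and each contributes one to the
variation. The new point here is the converse: all of the variation comes from
invariant accesses, whose existence is thereby proved.

\item We do \emph{not} prove that $U$ is a Jordan domain when $\partial U$
contains critical points. In that case Theorem~\ref{t:main} leaves open whether
the impression of a prime end with infinite orbit can be non-degenerate.
\end{enumerate}

Here is the idea behind the count. Let $z$ run along a level curve of the Green
function of $K$. The winding number of $f(z)-z$ differs from one only because
$f(z)$ sometimes crosses the external ray of $K$ through $z$, at a point
farther out than $z$. As $K$ is invariant, $f$ increases the Green function by
at most a bounded factor. So at such a crossing $z$ and $f(z)$ are at bounded
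hyperbolic distance outside $K$. Close to $K$ this can happen only near a fixed
point, and the preimages of the arc from $z$ to $f(z)$ then form an invariant
curve landing at that point. If $K$ has no cut points, each repelling fixed
point receives at most one access, and the count leaves room for just one fixed
point without any. For the hull of an attracting component this is the
attracting point, so all fixed points of the boundary are accessible from
outside.

\section{Preliminaries}\label{s:prelim}

\subsection{Hulls and Fatou components}
For a compact set $X$, let $T(X)$ be the union of $X$ and the bounded
components of $\C\sm X$. If $f(X)\subset X$, then $f(T(X))\subset T(X)$ because
$f$ is open. The interior of an admissible continuum $K$ lies in the Fatou set
by Montel's theorem. Each Fatou component is either contained in $K$ or
disjoint from $K$, and $K$ is admissible for every iterate of $f$.

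A bounded Fatou component is mapped properly onto a bounded Fatou component. A
bounded periodic component is simply connected, and is attracting, parabolic or
a Siegel disk. We need the following theorem, which for polynomials is due to
Sullivan.

\begin{thm}[\cite{DPU,PRW}]\label{t:nowand}
An entire function has no wandering Fatou component whose forward orbit is a
bounded subset of $\C$.
\end{thm}

\subsection{Prime ends}
Let $G$ be a bounded simply connected domain or the complement of a full
continuum. Uniformize $G$ by the unit disk or by its exterior. The \emph{rays}
of $G$ are the images of radial segments. The \emph{impression} of a point $x$
of the unit circle is the set of limits of images of sequences converging to
$x$. It is a point or a continuum, and depends upper semicontinuously on $x$.
The next facts can be found in \cite{Po}.

\begin{enumerate}
\item[(C1)] Connected subsets of $G$ of small diameter have uniformly small
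diameter in the uniformizing coordinate.
\item[(C2)] If a curve in $G$ converges to $p\in\partial G$, then in the
uniformizing coordinate it converges to a point $x$ of the circle, and the ray
at $x$ lands at $p$. Two such curves with the same $x$ are joined by arcs of
$G$ in arbitrarily small neighborhoods of $p$.
\item[(C3)] Almost every ray lands, and the rays landing at a given point form
a set of measure zero.
\end{enumerate}

\subsection{Parabolic points}
Let $f(p)=p$, $f'(p)=1$ and $\mult(p)=m+1$, and let $\ph$ be the branch of
$f^{-1}$ fixing $p$. There are $m$ invariant parabolic components attached at
$p$, which we call its \emph{basins}. In a coordinate
$w=\mathrm{const}\cdot(z-p)^{-m}$ the map becomes $w\mapsto w+1+o(1)$. The
region $|\arg(w-M)|\le 3\pi/4$, with $M$ large, gives $m$ \emph{petals}. These
are closed Jordan disks containing $p$. Each is mapped into itself and, apart
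from $p$, lies in one of the basins. The following is standard
\cite[\S10]{Mi}.

\begin{enumerate}
\item[(P1)] Near $p$, the closure of the complement of the petals consists of
$p$ and $m$ disjoint \emph{repelling sectors}. In these sectors
$|f(z)-p|>|z-p|$.
\item[(P2)] Near $p$, each repelling sector lies in the domain of a Fatou
coordinate $\Phi$. This is a conformal map onto a left half-plane with
$\Phi\circ\ph=\Phi-1$, and $\Phi'(z)(f(z)-z)\to1$ as $z\to p$ in the sector.
The $\ph^n$-images of a compact subset of the domain of $\Phi$ converge to $p$,
and lie in the sector and off the petals for large $n$.
\item[(P3)] There is $T>0$ such that each of the sets $\{\im\Phi\ge T\}$ and
$\{\im\Phi\le -T\}$ is contained in one of the basins.
\end{enumerate}

\subsection{Two results used only in Section~\ref{s:nocrit}}
A full continuum with empty interior is tree-like \cite{Bi}. Hence a theorem of
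Heath takes the following form.

\begin{thm}[\cite{He}]\label{t:heath}
A locally injective map of a continuum onto a full plane continuum with empty
interior is injective.
\end{thm}

\begin{thm}[\cite{LPS}]\label{t:lps}
Let $g$ be an orientation preserving real-analytic covering of the circle, of
degree at least two and without critical points. Suppose that every periodic
point, of period $n$ say, has a punctured neighborhood on which $(g^n)'>1$.
Then $g$ is real-analytically conjugate to a map whose derivative is greater
than $1$ everywhere except at its parabolic periodic points.
\end{thm}

\section{The tools, or from crossings to channels}\label{s:tools}

In this section $K$ is an admissible continuum. Subsection~\ref{ss:chan}
defines channels. In Subsection~\ref{ss:cross} we show that close to $K$ the
crossings described in the Introduction occur only inside channels.
Subsection~\ref{ss:count} computes the contribution of one channel and proves
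Theorem~\ref{t:count}.

\subsection{Channels}\label{ss:chan}
Let $K^+$ be the union of $K$ and the petals at all fixed points of $K$ with
multiplier $1$. A petal either lies in $K$ or meets $K$ only at its parabolic
point. Hence $K^+$ is a full continuum. It satisfies $f(K^+)\subset K^+$ and
has the same fixed points as $K$. Set $\Omega=\C\sm K^+$, so that
\begin{equation}\label{e:back}
f^{-1}(\Omega)\subset\Omega.
\end{equation}

Let $\psi$ map the exterior of the unit disk conformally onto $\Omega$, with
$\psi(\infty)=\infty$. Write points of $\Omega$ as $z=\psi(e^{y+2\pi ix})$ with
$y>0$. We call $x$ the \emph{angle} and $h(z)=y$ the \emph{height} of $z$, and
set $h=0$ on $K^+$. Thus $h$ is the Green function of $K^+$.

Call a fixed point $p\in K$ \emph{exposed} if $|f'(p)|>1$ or $f'(p)=1$. Let
$\ph$ be the branch of $f^{-1}$ fixing such a point. By \eqref{e:back} and (P1)
there is $r_0>0$ such that $\ph$ is univalent on the disk $D(p,r_0)$, maps
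$\Omega\cap D(p,r_0)$ into itself, and
\begin{equation}\label{e:out}
|\ph(z)-p|<|z-p|<|f(z)-p|
\quad\text{for } z\in\ol\Omega\cap D(p,r_0),\ z\ne p.
\end{equation}
In particular, $\ph^n\to p$ locally uniformly on $\Omega\cap D(p,r_0)$. We take
the same small $r_0$ for all exposed points.

\begin{dfn}\label{d:chan}
Let $p$ be exposed and $0<r\le r_0$. An \emph{$r$-channel} at $p$ is a
component of $\Omega\cap D(p,r)$ which $\ph$ maps into itself. Let $a(p)$ be
the number of $r$-channels at $p$. If a fixed point $p$ is not exposed, set
$a(p)=0$.
\end{dfn}

By the next lemma $a(p)$ does not depend on $r$. We therefore identify nested
channels.

\begin{lem}\label{l:chan}
Let $p$ be exposed.
\begin{enumerate}
\item Every $r$-channel contains a curve $\gamma\colon[0,\infty)\to\Omega$ which
satisfies $\gamma(s+1)=\ph(\gamma(s))$ and converges to $p$. For $r'<r$ it
contains exactly one $r'$-channel.
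\item As $r\to0$, a channel shrinks in the coordinates $(x,y)$ to a point
$(x_0,0)$, and the ray of angle $x_0$ lands at $p$. Distinct channels, at the
same point or at different points, have distinct angles $x_0\in\R/\Z$.
\item The number $a(p)$ is at most the number of components of $K^+\sm\{p\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Join a point $z$ of the channel to $\ph(z)$ inside the channel, and apply
the iterates of $\ph$ to this arc. A tail of the resulting curve lies in an
$r'$-channel. Two $r'$-channels in one $r$-channel are joined by an arc in the
latter. A high iterate of $\ph$ moves this arc into $D(p,r')$, so the two
coincide.

(2) This follows from (1), (C1) and (C2).

(3) Suppose that there are $q\ge2$ channels at $p$. By (2), $q$ rays land at
$p$, and they divide the plane into $q$ sectors. By (C3) every sector contains
points of $K^+\sm\{p\}$.
\end{proof}

\subsection{Crossing points}\label{ss:cross}
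For $z\in\Omega$, let $R_z$ be the closed part of the ray through $z$ which
runs from $z$ to infinity. Put $d(z)=\dist(z,K^+)$.

The function $h\circ f$ is continuous and subharmonic, and vanishes on $K^+$.
The maximum principle in the annulus $\{0<h<1\}$ gives a constant $C_0\ge1$
with
\begin{equation}\label{e:green}
h(f(z))\le C_0\,h(z)\qquad\text{whenever } h(z)\le1.
\end{equation}
Let $0<h(z)\le1$, and let $\ell$ be a subarc of $R_z$ from $z$ to a point of
height at most $C_0h(z)$. Then $\ell$ has bounded hyperbolic length. By Koebe's
theorems there is a constant $C_1$ such that
\begin{equation}\label{e:koebe}
\diam\ell\le C_1d(z),\qquad d(w)\ge d(z)/C_1\ \text{ for all } w\in\ell.
\end{equation}

Call $z\in\Omega$ a \emph{crossing point} if $f(z)\in R_z$. For a crossing
point of height at most $1$, the estimates \eqref{e:koebe} apply to the subarc
$\ell_z$ of $R_z$ from $z$ to $f(z)$.

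\begin{lem}\label{l:cross}
For every $r\le r_0$, all crossing points of sufficiently small height lie in
$r$-channels.
\end{lem}

\begin{proof}
Let $z_n$ be crossing points with $h(z_n)\to0$. Passing to a subsequence,
assume that $z_n\to p\in\partial K^+$. By \eqref{e:koebe} the arcs
$\ell_n=\ell_{z_n}$ shrink to $p$, so $f(p)=p$. A fixed point in $\partial K^+$
belongs to $J$, hence $\lambda=f'(p)$ satisfies $|\lambda|\ge1$. Let $\ph$ be
the branch of $f^{-1}$ fixing $p$.

If $p$ is exposed, then for large $n$ the arc $\ell_n\subset\Omega\cap D(p,r)$
joins $f(z_n)$ to its $\ph$-image $z_n$. So it lies in an $r$-channel.

\emph{It remains to exclude the case $|\lambda|=1$, $\lambda\ne1$.} Assume that
$p=0$ and put $\rho_n=|z_n|$. For large $n$ we have
$|f(z_n)-z_n|\ge|\lambda-1|\rho_n/2$, while $d(z_n)\le\rho_n$. By
\eqref{e:koebe} there is $c\in(0,1)$ such that
\[
c\rho_n\le d(w)\le|w|\le\rho_n/c\qquad\text{for all } w\in\ell_n.
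\]
The increment $\alpha_n$ of $\arg w$ along $\ell_n$ is congruent to
$\arg\lambda+o(1)$ modulo $2\pi$. Hence $|\alpha_n|\ge\alpha$ for some
$\alpha>0$. Fix an integer $q$ with $q\alpha>2\pi$ and $|\lambda^{-q}-1|<c/2$.

By \eqref{e:back}, the arcs $\ph^{q-1}(\ell_n),\dots,\ph(\ell_n),\ell_n$ form a
path in $\Omega$ from $\ph^q(f(z_n))$ to $f(z_n)$. The increment of the
argument along it is $q\alpha_n+o(1)$. For large $n$ both its endpoints lie in
the disk $D(f(z_n),c\rho_n)\subset\Omega$. Closing the path by a segment in
this disk changes the increment by less than $\pi$. We obtain a loop in
$\Omega$, of diameter $O(\rho_n)$, with non-zero winding number about $0$. This
is impossible for large $n$, since $K^+$ is a continuum containing $0$.
\end{proof}

The next proof uses the space of backward orbits at a fixed point, as do the
classical proofs that finitely many rays land there.

\begin{lem}\label{l:fin}
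There is $\e>0$ such that only finitely many $r_0$-channels contain crossing
points of height less than $\e$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:cross} it is enough to consider crossing points $z$ very close
to one exposed point $p$. By \eqref{e:koebe} there is a small constant $c>0$
such that the disk $B_z=D(z,c|f(z)-z|)$ lies in $\Omega$, and hence in the
channel of $z$.

If $p$ is repelling, the quotient of a punctured neighborhood of $p$ by $\ph$
is a torus. It carries the flat metric given by the logarithm of the
linearizing coordinate. If $f'(p)=1$, the coordinates $\Phi$ project the
repelling sectors to $m$ flat cylinders $\C/\Z$. In both cases, by Koebe's
theorem, the projection of $B_z$ contains a flat disk of a fixed radius about
the projection of $z$. Each channel is invariant under $\ph$, so distinct
channels have disjoint projections. Comparing areas, we obtain the lemma in the
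repelling case. In the parabolic case we find that only finitely many channels
contain such a point $z$ with $|\im\Phi(z)|\le T$.

Now let two channels in the same repelling sector contain points with
$\im\Phi\ge T$. The set $\{\im\Phi\ge T\}$ is connected and lies in a basin.
This basin meets $\Omega$, so it is disjoint from $K$. Join the two points by
an arc in this set. By (P2), a high iterate of $\ph$ moves the arc into
$\Omega\cap D(p,r_0)$, so the two channels coincide. The same argument applies
to $\im\Phi\le-T$.
\end{proof}

\subsection{The count}\label{ss:count}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Let $M$ be the left-hand side of the identity, and fix $b\in K$. For
$z\in\Omega$ the domain $\C\sm R_z$ is simply connected and contains $K^+$. Let
$L(z,w)$ be the branch of
\[
\log\frac{w-z}{b-z},\qquad w\in\C\sm R_z,
\]
which vanishes at $w=b$. It is jointly continuous in $z$ and $w$.

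Choose $\e_0\in(0,1)$ so that $f$ has no fixed point of height in $(0,\e_0)$.
On the strip $x\in\R$, $0<y<\e_0$ choose a continuous branch $\Lambda(x,y)$ of
$\log\frac{f(z)-z}{b-z}$, where $z=\psi(e^{y+2\pi ix})$. Away from crossing
points the function
\[
n(x,y)=\frac{\Lambda(x,y)-L(z,f(z))}{2\pi i}
\]
is integer-valued and locally constant. By the argument principle,
\[
n(x+1,y)=n(x,y)+M-1.
\]

Let $X_0\subset\R$ be the set of $x$ such that $(x,0)$ is a limit of crossing
points. By Lemmas~\ref{l:chan}, \ref{l:cross} and \ref{l:fin}, the set $X_0$ is
finite modulo $1$ and consists of angles of channels. For $x\notin X_0$ the
function $n$ is constant near $(x,0)$. Denote its value there by $n(x)$. Then
$n(x)$ is locally constant on $\R\sm X_0$, and $M-1$ is the sum of its jumps
over one period.

\emph{We claim that $n(x)$ jumps by exactly $1$ at the angle $x_0$ of every
channel.} This implies that all these angles lie in $X_0$, and proves the
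theorem.

Let the channel be at $p$. Extend the curve from Lemma~\ref{l:chan}(1) to a
curve $\gamma\colon\R\to\Omega$ which tends to $\infty$ as $s\to-\infty$. Take
$r$ so small that $\gamma((-\infty,1])$ is disjoint from the closed disk
$\ol D(p,r)$ and from its $f$-image. The algebraic intersection number of
$\gamma$ with the circle $\partial D(p,r)$ is non-zero. Hence some component $Q$
of $\Omega\cap\partial D(p,r)$ separates the two ends of $\gamma$ in $\Omega$.

By (C1) and (C2), for small $r$ the arc $Q$ lifts to an arc in the strip with
endpoints $(x_-,0)$ and $(x_+,0)$, where $x_-<x_0<x_+$ and $[x_-,x_+]$ contains
no point of $X_0$ other than possibly $x_0$. Orient $Q$ from $x_-$ to $x_+$.
Let $q_-,q_+\in K^+$ be its endpoints in the plane, and regard $\ol Q$ as
parametrized by a closed interval. We must show that $n(x_+)-n(x_-)=1$.

By \eqref{e:out}, $f(\ol Q)$ is disjoint from $\ol Q$. So there is a continuous
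branch $E(z,u)$ of $\log\frac{f(u)-z}{b-z}$ on $Q\times\ol Q$ with
$E(z,q_-)=L(z,f(q_-))$. Then
\[
E(z,q_+)=L(z,f(q_+))+2\pi i\nu
\]
for an integer $\nu$ independent of $z\in Q$.

\emph{First we show that $n(x_+)-n(x_-)=\nu$.} The height tends to zero at each
end of $Q$. Hence there are points $z\in Q$ arbitrarily close to the end
$q_\pm$ such that $h\le h(z)$ on the subarc $A$ of $\ol Q$ between $z$ and
$q_\pm$. By \eqref{e:green} we have $h\le C_0h(z)$ on $f(A)$. If $f(A)$ met
$R_z$, then by \eqref{e:koebe} it would do so within distance $C_1d(z)$ of $z$.
But $f(A)$ is close to $f(q_\pm)\ne q_\pm$. Thus $f(A)$ misses $R_z$, and
\[
E(z,z)-L(z,f(z))=E(z,q_\pm)-L(z,f(q_\pm)).
\]
The right-hand side is $0$ at the first end and $2\pi i\nu$ at the second. As
$E(z,z)-\Lambda$ is constant along $Q$, we get $n(x_+)-n(x_-)=\nu$.

\emph{Now we show that $\nu=1$.} By its definition, $\nu$ is the winding number
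about $z\in Q$ of the loop obtained by closing $f(\ol Q)$ with a path in a
sufficiently small neighborhood of $K^+$. So $\nu$ is the algebraic
intersection number of $f(\ol Q)$ with any path in $\Omega$ joining $z$ and
$\infty$. The sign convention is the one for which $Q\cdot\gamma=1$.

Let $z=\gamma(s_0)$ be the last point of $\gamma$ on $Q$. Using the choice of
$r$, and applying the orientation preserving homeomorphism $\ph$, we obtain
\[
\nu=f(\ol Q)\cdot\gamma|_{(-\infty,s_0]}
=f(\ol Q)\cdot\gamma|_{[0,s_0]}
=Q\cdot\gamma|_{[1,s_0+1]}
=Q\cdot\gamma=1.\qedhere
\]
\end{proof}

\section{Non-repelling cycles and bounded Fatou components}\label{s:sep}

We now apply the count to continua without cut points and prove
Theorem~\ref{t:sep}. For an admissible continuum $K$, let $c(K)$ be the number
of fixed points of $K$ which are not exposed, plus the number of invariant
parabolic components contained in $K$. Every invariant Fatou component in $K$
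contributes one to $c(K)$, either by itself or through its attracting point or
center.

\begin{lem}\label{l:one}
Let $K$ be admissible, and suppose that $K\sm\{p\}$ is connected for every
$p\in\partial K$. Then $c(K)\le1$. If $c(K)=1$, then there is a channel at
every exposed fixed point of $K$.
\end{lem}

\begin{proof}
Put $\delta(p)=\mult(p)-a(p)$. By Theorem~\ref{t:count}, $\sum_p\delta(p)=1$.
If $p$ is not exposed, then $\delta(p)=1$. If $p$ is repelling, then
$K^+\sm\{p\}$ is connected, and $\delta(p)\ge0$ by Lemma~\ref{l:chan}(3).

Let $f'(p)=1$, and let $j$ of the $m$ basins of $p$ lie in $K$. Then
$K^+\sm\{p\}$ has at most $1+m-j$ components, so $\delta(p)\ge j$.

Adding these inequalities gives $c(K)\le1$. If $c(K)=1$, all of them are
equalities. Then $a(p)=1$ at repelling points, and $a(p)=m+1-j\ge1$ at points
with multiplier $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sep}]
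(1) Let $p\in\partial U$ be periodic. Passing to an iterate, assume that $U$
and $p$ are fixed. The continuum $K=T(\ol U)$ is admissible. For
$z\in\partial K$ the set $\ol U\sm\{z\}$ is connected, and it meets the
boundary of every bounded component of $\C\sm\ol U$. So $K\sm\{z\}$ is
connected, and Lemma~\ref{l:one} applies. Since $U$ already contributes one to
$c(K)$, the point $p$ is exposed and has a channel. By Lemma~\ref{l:chan}(1) it
is accessible from $\C\sm K$.

(2) We may assume that $U$ and $V$ are invariant. Suppose that $\ol U\cap\ol V$
contains two points. Then $K=T(\ol U\cup\ol V)$ is admissible and, as in (1),
no point of $\partial K$ disconnects it. But $c(K)\ge2$, contrary to
Lemma~\ref{l:one}. So the invariant set $\ol U\cap\ol V$ has at most one point.
\end{proof}

\begin{cor}\label{c:hidden}
Let $U$ be a bounded invariant Fatou component. Every bounded component $W$ of
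$\C\sm\ol U$ is a Fatou component which is eventually mapped onto $U$.
\end{cor}

\begin{proof}
The domain $W$ lies in the interior of $T(\ol U)$, and
$\partial W\subset\partial U\subset J$. So $W$ is a Fatou component. Its images
are Fatou components in $T(\ol U)$ with boundaries in $\partial U$. By
Theorem~\ref{t:nowand} one of them is periodic, and by Theorem~\ref{t:sep}(2)
it equals $U$.
\end{proof}

\section{Main theorem for attracting and parabolic components}\label{s:main}

This section proves parts (1)--(3) of Theorem~\ref{t:main} and
Corollary~\ref{c:wada}. We replace $f$ by $f^N$, so that $U$ is invariant, and
set $K=T(\ol U)$. Note that $U$ is a component of the interior of $K$.

A Riemann map conjugates $f|_U$ to a Blaschke product $B$ of degree $k\ge2$.
The Julia set of $B$ is the whole unit circle. In the parabolic case this holds
because the hyperbolic distance between consecutive points of an orbit tends to
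zero, see \cite{DM}. Hence on the circle $B$ is topologically conjugate to
$\si(t)=kt$ on $\R/\Z$. We use this conjugacy to label the prime ends of $U$ by
\emph{internal angles} $t$.

Let $F_t$ be the impression of the prime end $t$. We call it a \emph{fiber}.
The fibers cover $\partial U$, and $f(F_t)=F_{\si(t)}$.

\subsection{Walls and fibers}

\begin{lem}\label{l:land}
If $t$ is periodic, then the ray of $U$ with angle $t$ lands at a periodic
point $p_t\in F_t$. Distinct periodic angles give distinct points.
\end{lem}

\begin{proof}
The argument is classical. Let $t$ have period $n$. If $t$ is repelling for
$B^n$, take a curve in the disk which converges non-tangentially to this prime
end and is invariant under the local inverse of $B^n$. Along the corresponding
curve in $U$, the hyperbolic distance from $z$ to $f^n(z)$ is bounded, so the
Euclidean distance tends to zero. The limit set of the curve is connected and
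consists of fixed points of $f^n$. Hence it is a point. The only other
possibility is that $U$ is parabolic and $t$ is the Denjoy--Wolff point of $B$.
Then take a forward invariant curve in a petal. In both cases (C2) shows that
the ray lands.

If two rays of $U$ landed at one point, they would bound a Jordan domain in the
interior of $K$, and thus in $U$. All rays between them would land at the same
point, contrary to (C3).
\end{proof}

By Theorem~\ref{t:sep}(1) and (C2), some ray of $\C\sm K$ also lands at $p_t$.
Choose one.

\begin{dfn}\label{d:wall}
For a periodic angle $t$, the \emph{wall} $W_t$ is the union of the ray of $U$
with angle $t$, the point $p_t$, and the chosen ray of $\C\sm K$.
\end{dfn}

Two distinct walls $W_t$ and $W_{t'}$ form, together with $\infty$, a Jordan
curve which meets $\partial U$ only at $p_t$ and $p_{t'}$. Its two \emph{sides}
correspond to the two arcs into which $t$ and $t'$ divide $\R/\Z$. If
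$s\ne t,t'$, then $F_s$ lies in the closure of the side corresponding to $s$.
Walls take the place of the rational ray pairs of \cite{BCLOS}.

\begin{lem}\label{l:fibers}
Distinct fibers are disjoint, and $K=\ol U$. Every fiber is full and has empty
interior.
\end{lem}

\begin{proof}
Let $s\ne s'$. If periodic angles $t,t'\notin\{s,s'\}$ separate $s$ from $s'$,
then $F_s\cap F_{s'}\subset\{p_t,p_{t'}\}$. Periodic angles are dense, so we
can choose two disjoint pairs of this kind. By Lemma~\ref{l:land},
$F_s\cap F_{s'}=\emptyset$. In particular, $F_s$ misses $W_t$ for $t\ne s$. So
$F_s$ and $F_{s'}$ lie in different \emph{open} sides of $W_t\cup W_{t'}$.

\emph{Suppose that $\C\sm\ol U$ has a bounded component $W$.} It is disjoint
from all walls, so it lies on one side of each pair of walls. By the previous
paragraph $\partial W$ cannot meet two fibers. Thus $\partial W\subset F_s$ for
some $s$. By Corollary~\ref{c:hidden}, $f^n(W)=U$ for some $n$. Then
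$\partial U=f^n(\partial W)\subset F_{\si^n(s)}$, which is absurd. Hence
$K=\ol U$.

Fibers lie in $\partial U$, so they have empty interior. A bounded component of
$\C\sm F_s$ would be an open subset of $K$ with boundary in $\partial U$. It
would therefore equal $U$, and again we would have $\partial U\subset F_s$.
\end{proof}

It follows that the inverse of the Riemann map extends to a continuous map
$\Pi\colon\ol U\to\ol\D$. It collapses each fiber to the corresponding point of
the circle and satisfies $\Pi\circ f=B\circ\Pi$.

\subsection{Periodic fibers}
So far the count has been used to produce accesses. Now we use it in the
opposite direction, as in \cite{BFMOT,BCLOS}: a non-degenerate periodic fiber
would have too many of them.

\begin{lem}\label{l:perfib}
If $t$ is (pre)periodic, then $F_t$ is a point.
\end{lem}

\begin{proof}
Preimages of points are discrete, so we may assume that $t$ is periodic and,
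passing to an iterate, that it is fixed. Suppose that $Y=F_t$ is not a point.
By Lemma~\ref{l:fibers}, $Y$ is an admissible continuum, and $Y\subset J$. By
Lemma~\ref{l:one}, applied to $K$, every fixed point $p\in Y$ is exposed and
has a channel with respect to $K$. We show that, with respect to $Y$,
\begin{equation}\label{e:many}
a(p)\ge\mult(p).
\end{equation}
This contradicts Theorem~\ref{t:count} for $Y$.

If $p$ is repelling, the invariant curve in its channel with respect to $K$
avoids $Y$. So it determines a channel with respect to $Y$, and \eqref{e:many}
holds.

Let $f'(p)=1$ and $\mult(p)=m+1$. In each of the $m$ repelling sectors consider
the two curves $\im\Phi=\pm T$. They are invariant under $\ph$. By (P2) and
(P3), near $p$ they avoid both $Y$ and the petals. Hence each of them
determines a channel. Channels in different sectors are distinct.

\emph{It remains to find a sector whose two curves determine different
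channels.} Take a very small continuum $Y_0\subset Y$ containing $p$. Since
$Y_0\subset J$, the set $Y_0\sm\{p\}$ lies in the union of $m$ disjoint
half-strips $|\im\Phi|<T$, one in each sector. For one of these half-strips
$S$, the set $Y_0\cap(S\cup\{p\})$ is a continuum joining $p$ to a point
$q\in S$. Suppose that the two curves bounding $S$ were joined by an arc in a
channel. The image of this arc under a high iterate of $\ph$ would cross $S$
from top to bottom, to the left of $q$ in the coordinate $\Phi$. So it would
meet $Y_0$. But it lies in the channel, a contradiction. Thus $a(p)\ge m+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(1)--(3)]
Parts (1) and (2) follow from Lemmas~\ref{l:fibers} and \ref{l:perfib}. A
periodic point of $\partial U$ lies in a unique fiber $F_t$, so $t$ is
periodic. By Lemma~\ref{l:perfib} the point is $p_t$, which is the landing
point of a ray of $U$.
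\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wada}]
Let $U'$ be a bounded Fatou component such that $U=f^n(U')$ is attracting or
parabolic. Suppose that $W$ is a bounded component of $\C\sm\ol{U'}$. The
iterates of $f$ are bounded on $\partial W\subset\partial U'$, so $W$ is a
Fatou component. Then $f^n(W)$ is a bounded Fatou component with boundary in
$\partial U$. By Theorem~\ref{t:main}(1) it equals $U$.

Choose a periodic angle $t$ and a point $z\in\partial W$ with $f^n(z)=p_t$ and
$(f^n)'(z)\ne0$. This is possible because $\ol W$ contains only finitely many
critical points of $f^n$. Since $F_t=\{p_t\}$ and $\Pi$ is continuous, there
are arbitrarily small connected subsets of $U$ which contain all points of $U$
near $p_t$. Hence only one component of $f^{-n}(U)$ has $z$ on its boundary. As
$z\in\partial W\subset\partial U'$, we get $W=U'$, a contradiction.
\end{proof}

\section{Boundaries without critical points}\label{s:nocrit}

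We keep the notation of Section~\ref{s:main} and assume that $\partial U$
contains no critical point. The aim is to show that every fiber is a point. We
use the external map of Douady and Hubbard \cite{DH}. Its expansion properties
were applied in a similar way to Siegel disks of polynomials by Ch\'eritat and
Roesch \cite{CR}.

\begin{lem}\label{l:total}
In some neighborhood of $K$ the set $f^{-1}(K)$ coincides with $K$.
\end{lem}

\begin{proof}
Otherwise there are points $z_n\notin K$ with $f(z_n)\in K$ and $z_n\to z$,
where $z\in F_t$ for some $t$. Choose $u_n\in\ol\D$ with $u_n\to\Pi(z)$ and
$B(u_n)=\Pi(f(z_n))$. Since $f$ maps $\Pi^{-1}(u_n)$ onto $\Pi^{-1}(B(u_n))$,
there are points $z_n'\in\Pi^{-1}(u_n)$ with $f(z'_n)=f(z_n)$. Every limit
point of the sequence $z'_n$ lies in $F_t$ and is mapped to $f(z)$. By
Lemma~\ref{l:fibers} and Theorem~\ref{t:heath}, $f$ is injective on $F_t$.
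Hence $z'_n\to z$. As $z'_n\ne z_n$, the point $z$ is critical, a
contradiction.
\end{proof}

By Lemma~\ref{l:total}, the uniformization of $\C\sm K$ conjugates $f$ near $K$
to a map $g$ of a one-sided neighborhood of the circle. By reflection, $g$
extends to a real-analytic covering of the circle without critical points, the
\emph{external map}.

\begin{lem}\label{l:ext}
There is a continuous monotone circle map $\vartheta$ of degree one such that
$\vartheta\circ g=\si\circ\vartheta$ and the impression of each prime end $x$
of $\C\sm K$ lies in $F_{\vartheta(x)}$. The map $g$ satisfies the hypotheses
of Theorem~\ref{t:lps}.
\end{lem}

\begin{proof}
Two distinct fibers are separated by a pair of walls, which can be chosen not
to contain the ray of angle $x$. The impression of $x$ lies in the closure of
one side of this pair. So it meets only one fiber, and this defines
$\vartheta(x)$. The walls have the same cyclic order inside and outside $K$.
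Hence $\vartheta$ is monotone of degree one. Its image contains all periodic
angles, so it is continuous. The map $f$ sends the impression of $x$ into that
of $g(x)$, which gives $\vartheta\circ g=\si\circ\vartheta$. In particular, $g$
has degree $k$.

Let $g^n(x)=x$. Then $t=\vartheta(x)$ is periodic, and all prime ends in the
arc $\vartheta^{-1}(t)$ have impression $\{p_t\}$. By (C3) this arc is the
point $x$. Since $\si^n$ moves nearby points away from $t$ and $\vartheta$ is
monotone, $g^n$ moves nearby points away from $x$ on both sides. As $g^n$ is
analytic, $(g^n)'>1$ in a punctured neighborhood of $x$.
\end{proof}

Apply Theorem~\ref{t:lps} and lift to the real line. We may now assume that $g$
is holomorphic in a strip around $\R$, whose upper half modulo $\Z$ is
identified with a collar of $K$ in $\C\sm K$. On $\R$ we have $g'>1$ except on
the set $P$ of lifts of parabolic periodic points, where $g'=1$. This set is
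finite modulo $\Z$, and $g(P)\subset P$.

Let $\mathcal N$ be the union of $K$ and a thin collar $0<y<y_1$. We choose
$y_1$ so small that on the closed collar $g$ has no critical points and
$\im g(\zeta)$ is comparable to $\im\zeta$. For $\alpha,\e>0$ set
\[
G=\{x+iy:\ 0<y<\e,\ \ y\le\alpha\dist(x,P)\},
\]
where the last condition is omitted if $P=\emptyset$. Let $\Sigma$ be the union
of $K$ and the part of the collar corresponding to $G$.

\begin{lem}\label{l:trap}
For suitable $\alpha$ and $\e<y_1$ we have
$f^{-1}(\Sigma)\cap\ol{\mathcal N}\subset\Sigma$.
\end{lem}

\begin{proof}
In $\ol{\mathcal N}$, the preimage of $K$ is $K$. So let $0<\im\zeta\le y_1$
and $g(\zeta)\in G$. Then $\im\zeta=O(\e)$.

Suppose first that $\zeta=x_0+u$ with $x_0\in P$ and $|u|<\rho$, where $\rho$
is a small constant. Write $g(\zeta)=g(x_0)+v$. Since $g'-1$ has an isolated
minimum $0$ at $x_0$,
\[
u=v-Av^{2j+1}+O(v^{2j+2}),\qquad A>0,\ j\ge1,
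\]
and the power series has real coefficients. Let $\theta\le\arctan\alpha$ be the
angle between $v$ and the real axis. On passing from $v$ to $u$, the imaginary
part and the angle with the real axis change by
\[
-A|v|^{2j+1}\sin(2j+1)\theta+O(|v|^{2j+2}\theta)
\quad\text{and}\quad
-A|v|^{2j}\sin2j\theta+O(|v|^{2j+1}\theta)
\]
respectively. Both quantities are negative if $\alpha$ and $\rho$ are small.
Hence $\zeta\in G$.

With $\alpha$ and $\rho$ fixed, suppose that $\dist(\zeta,P)\ge\rho$. For small
$\e$ the derivative $g'(\re\zeta)$ exceeds $1$ by a definite amount. Therefore
$\im\zeta<\im g(\zeta)<\e$. The second condition in the definition of $G$ also
holds when $\e$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(4)]
Let $t$ be an angle which is not (pre)periodic. Let $\Theta$ consist of the
angles in $\vartheta(P)$ and, if $U$ is parabolic, the angle of its parabolic
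point. This is a finite set of periodic angles. Since $\si$ is expanding, the
orbit of $t$ has a limit point $s\notin\Theta$, say $\si^{n_j}(t)\to s$.

Points of $\C\sm K$ near $F_s$ have external coordinates near the compact set
$\vartheta^{-1}(s)$, which is disjoint from $P$. Hence $\Sigma$ contains a
neighborhood of $F_s$. The critical points in $\mathcal N$ all lie in $U$.
There are finitely many of them, and their orbits converge to the attracting or
parabolic point of $U$, which is not in $F_s$. As $F_s$ is full, it has a
Jordan neighborhood $D\subset\Sigma$ which avoids these orbits. For large $j$
the fibers $F_{\si^{n_j}(t)}$ lie in a fixed compact subset of $D$.

\emph{We show that $D$ pulls back univalently along the orbit of $F_t$.} Let
$D_0=D$. For $1\le i\le n_j$, let $D_i$ be the component of $f^{-1}(D_{i-1})$
containing $F_{\si^{n_j-i}(t)}$. Suppose that $D_{i-1}\subset\Sigma$. By
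Lemma~\ref{l:trap}, $D_i\cap\ol{\mathcal N}\subset\Sigma$. Since $D_i$ is
connected and meets $K$, and $\ol\Sigma\subset\mathcal N$, it follows that
$D_i\subset\Sigma$. By the choice of $D$ there are no critical points in $D_i$.
So by induction $f\colon D_i\to D_{i-1}$ is a conformal isomorphism. We obtain
branches $\ph_j\colon D\to\Sigma$ of $f^{-n_j}$ which map $F_{\si^{n_j}(t)}$
onto $F_t$.

\emph{Every limit function of the bounded sequence $\ph_j$ is constant.}
Suppose that a subsequence converges to a non-constant function $\ph_\infty$,
and take $z\in F_s$. Then $\ph_\infty(z)\in J$, and a fixed neighborhood of
this point lies in $\ph_j(D)$ for all large $j$ in the subsequence. The
corresponding iterates $f^{n_j}$ are bounded on this neighborhood. This is
impossible, because the neighborhood contains a repelling periodic point.

It follows that $F_t$ is a point. Together with Lemma~\ref{l:perfib}, this
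shows that all fibers are points. They are distinct by Lemma~\ref{l:fibers}, so
$\Pi\colon\ol U\to\ol\D$ is a homeomorphism and $U$ is a Jordan domain.
\end{proof}

\end{document}
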